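\documentclass[11pt]{amsart}
\usepackage{microtype,fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gam}{\Gamma}
\newcommand{\mE}{\mathcal E}
\newcommand{\mB}{\mathcal B}
\newcommand{\mS}{\mathcal S}
\newcommand{\iw}{\mathcal{IW}}
\newcommand{\outr}{Out(F_r)}

\begin{document}

\title{Stretch Factors in $\outr$:\\ Achieved Numbers by Rank and Index List}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Thurston identifies the growth rates of free group automorphisms when the rank is allowed to vary. We consider fully irreducible outer automorphisms of a fixed rank, or with a fixed index list, and determine their stretch factors up to powers and up to an absolute additive constant. The answer is governed by the prime $2$. If a Perron number has degree $d$, and $0$ is a root of multiplicity $d_0$ of its minimal polynomial modulo $2$, then the least rank in which one of its powers is a stretch factor is $\max\{d/3,d_0/2\}+O(1)$. For a prescribed index list, $d-d_0$ is bounded in terms of the rank and the number of singularities, while $d_0$ is bounded by the failure of the Poincar\'e--Hopf equality. Up to an additive constant in the second bound, there are no other restrictions.
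\end{abstract}

\maketitle

\section{Introduction}

Two basic conjugacy invariants of a fully irreducible outer automorphism of the free group $F_r$ are its stretch factor and its index list. This paper is about which values they can take together.

\subsection{Main result}

Recall that $\phi\in\outr$ is \emph{fully irreducible} when no conjugacy class of a nontrivial proper free factor is $\phi$-periodic. Its \emph{stretch factor} is the exponential growth rate of word length under iteration of $\phi$. This is a \emph{Perron number}, that is, a real algebraic integer $\lambda>1$ exceeding the modulus of each of its other conjugates. We say that a set of fully irreducibles \emph{achieves} $\lambda$ if one of its members has stretch factor $\lambda^k$ for some integer $k\geq1$.

\begin{qst}\label{Q}
Which Perron numbers are achieved in $\outr$? Which are achieved with a given index list?
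\end{qst}

Let $\lambda$ be a Perron number of degree $d$. Its \emph{even degree} $d_0$ is the multiplicity of $0$ as a root of its minimal polynomial reduced modulo $2$. Its \emph{odd degree} is $d_1=d-d_0$.

\begin{thmA}
Let $\lambda$ be a Perron number and put
$$r(\lambda)=\max\Big\{\frac{d+3}{3},\ \frac{d_0+3}{2}\Big\}.$$
The fully irreducible elements of $\outr$ do not achieve $\lambda$ if $r<r(\lambda)$, and they do achieve $\lambda$ if $r\geq r(\lambda)+120$.
\end{thmA}

The existence statement follows from a finer theorem about the strata $\mS(r;k_1,\dots,k_\ell)$, which are defined in the next subsection.

\begin{thmB}
Let $\mS=\mS(r;k_1,\dots,k_\ell)$ be a stratum of deficit $\delta$, and let $\lambda$ be a Perron number.
\begin{enumerate}
\item If $\mS$ achieves $\lambda$, then $d_1\leq r+\ell-1$ and $d_0\leq\delta-1$.
\item If $d_1\leq r+\ell-1$ and $d_0\leq\delta-240$, then $\mS$ achieves $\lambda$. It does so with an element whose ideal Whitehead graph is a disjoint union of complete graphs.
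\end{enumerate}
\end{thmB}

The condition on $d_1$ is the same in both parts. We have not optimized the constants $120$ and $240$, and we leave open the cases that fall between the two bounds. In particular, part (2) says nothing about strata of deficit less than $240$.

\subsection{A definition of the strata}

The \emph{ideal Whitehead graph} $\iw(\phi)$ of Handel and Mosher \cite{hm11} records how the leaves of the attracting lamination of $\phi$ are asymptotic to one another (see Subsection \ref{ss:wg}). If its components have $k_1,\dots,k_\ell\geq3$ vertices, then the \emph{index list} of $\phi$ is $(1-\frac{k_1}2,\dots,1-\frac{k_\ell}2)$. We call
$$\delta=2r-2-\sum_{i=1}^{\ell}(k_i-2)$$
the \emph{deficit}. The index inequality of \cite{gjll} says that $\delta\geq0$, and the \emph{ageometric} fully irreducibles are those for which it is strict. For $\ell\geq1$ and $\delta\geq1$, the \emph{stratum} $\mS(r;k_1,\dots,k_\ell)$ is the set of ageometric fully irreducible $\phi\in\outr$ with this index list.

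\subsection{Context}

Masur and Smillie \cite{ms93} found the index lists of pseudo-Anosov homeomorphisms, and Handel and Mosher \cite{hm11} asked for the corresponding result in $\outr$. Pfaff \cite{pIII} decided which connected five-vertex graphs are ideal Whitehead graphs in rank three, by composing elementary moves while keeping track of the turns they create. We also compose elementary moves, and we keep track of an eigenvalue as well.

\subsubsection{Comparison with mapping class groups}

A pseudo-Anosov stretch factor $\lambda$ is a unit, and its conjugates have moduli between $\lambda^{-1}$ and $\lambda$ \cite{f85}. In the range of Theorem B(2), the moduli of the conjugates of a Perron number play no role, and neither does any odd prime. On a surface the Poincar\'e--Hopf formula leaves no deficit. Theorem B gives the deficit of a free group automorphism an arithmetic meaning: up to a bounded error, it is the largest even degree that the stratum achieves.

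\subsubsection{Consequences}

A Perron number has $d_0=0$ exactly when its norm is odd, as is the case for every unit. For these numbers Theorem B is an exact criterion:
\begin{quote}
\emph{A stratum $\mS(r;k_1,\dots,k_\ell)$ of deficit at least $240$ achieves a Perron number of odd norm if and only if its degree is at most $r+\ell-1$.}
\end{quote}
By Theorem A, such a number $\lambda$ is first achieved in rank $d/3+O(1)$. The number $2\lambda$ generates the same field, but it has $d_0=d$ and is first achieved in rank $d/2+O(1)$. Every Perron number of degree $d$ is achieved in every rank $r\geq d/2+122$.

\subsection{Related work}

Thurston \cite{t14} proved that every weak Perron number is the growth rate of an irreducible train track representative of a free group automorphism; see \cite{ddh} for a detailed account. His theorem rests on Lind's theorem for nonnegative matrices \cite{l84}. It does not specify the rank or the index list, and it does not assert full irreducibility. Passing to powers is unavoidable in Theorem A, because there are cubic Perron numbers that require arbitrarily large nonnegative integer matrices \cite{y21}. For surfaces, Strenner \cite{s17} determined the degrees of stretch factors in each genus, and Pankau \cite{p20} realized a power of each Salem number.

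That every stratum is nonempty was proved by Pfaff \cite{p13} in rank three and by Coulbois and Lustig \cite{cl15} in every rank $r\geq3$. Our insertion move is adapted from \cite{cl15}, and the idea of excluding Nielsen paths with a ``legalizing'' map comes from \cite{cl15,cl15b}. Reduction modulo $2$ was used by Gaboriau and Levitt \cite{gl95} to bound the rank of an action on an $\RR$-tree. The inequality $d_1\leq r+\ell-1$ is a train track version of their estimate, and the inequality $d\leq3r-3$ is standard. The main contributions here are the bound on $d_0$ and, above all, the converse.

\section{Preliminary definitions and notation}

This section fixes our language for train track maps and states the results we quote. Section \ref{s:un} proves the obstructions. Section \ref{s:con} builds a train track map with a prescribed eigenvalue, and Section \ref{s:ach} shows that it represents an element of the required stratum.

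\subsection{Gates and legal maps}

Let $\Gam$ be a finite connected graph with edge set $\mE$. An oriented edge $e$ also denotes its initial direction, so that $\bar e$ denotes its terminal direction. A \emph{turn} is an unordered pair of directions at a vertex, and the path $ee'$ \emph{takes} the turn $\{\bar e,e'\}$.

\begin{df}[Legal maps]
A \emph{gate structure} is a partition of the directions at each vertex into \emph{gates}. A turn is \emph{legal} if its directions lie in different gates, and a path is legal if it takes only legal turns. A \emph{legal map} is a homotopy equivalence $\Gam\to\Gam$ sending vertices to vertices, edges to nontrivial legal edge paths, and legal turns to legal turns.
\end{df}

A composition of legal maps is legal. Hence a legal map is a \emph{train track map}: all of its iterates are locally injective on edges. The gates \emph{of} a train track map are the classes of directions identified by some iterate.

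\begin{nt}[Counts and weights]
For an edge path $\gamma$, the vector $[\gamma]\in\ZZ^{\mE}$ counts the crossings of each edge, without regard to orientation. We write $e$ for $[e]$. The \emph{transition matrix} $A_h$ of a map $h$ is given by $A_he=[h(e)]$. For legal maps, $A_{h\circ h'}=A_hA_{h'}$. A \emph{weighting} is a homomorphism $y$ from $\ZZ^{\mE}$ to an abelian group, and $y(\gamma)$ means $y([\gamma])$. We say that $h$ \emph{transforms} $y$ into $yA_h$. Transforming by $h_1$, then $h_2$, and so on up to $h_m$, is the same as transforming by $h_1\circ\dots\circ h_m$.
\end{nt}

By \cite{bh92}, each fully irreducible $\phi$ has a train track representative on a graph with all valences at least three. The transition matrix of any train track representative without invariant forests is primitive, and its spectral radius is the stretch factor. All representatives below are of this kind.

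\subsection{Periodic Nielsen paths and Whitehead graphs}\label{ss:wg}

Let $f$ be a train track map with primitive transition matrix, and give $\Gam$ the gates of $f$. A \emph{periodic Nielsen path (pNP)} is a nontrivial reduced path that is homotopic, rel endpoints, to its image under some iterate of $f$. If there is a pNP, then there is one with exactly one illegal turn \cite[Lemma 3.4]{bh92}.

A turn is \emph{taken by $f$} if it is taken by some $f^n(e)$. The \emph{local Whitehead graph} at a vertex has the directions there as vertices and the taken turns as edges. At a periodic vertex, each gate contains one periodic direction, and these directions span the \emph{stable Whitehead graph}. We use the following two results.

\begin{prop}[\cite{hm11}; see also \cite{mp16}]\label{p:age}
A fully irreducible $\phi$ is ageometric if and only if some positive power has a train track representative without pNPs. For such a representative, $\iw(\phi)$ is the disjoint union of the stable Whitehead graphs at the periodic vertices with at least three gates.
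\end{prop}

\begin{prop}[Full Irreducibility Criterion, \cite{pII}]\label{p:fic}
A train track representative with primitive transition matrix, connected local Whitehead graphs and no pNPs represents a fully irreducible outer automorphism.
\end{prop}

\subsection{Even and odd degrees}

Let $\lambda=\lambda_1,\dots,\lambda_d$ be the conjugates of a Perron number. Viewed in an algebraic closure of $\QQ_2$, exactly $d_0$ of them have positive valuation, and the other $d_1$ are units. The polynomial $\prod(X-\lambda_i^k)$ is a power of the minimal polynomial of $\lambda^k$ and has $\lambda^k$ as a simple root, so it is that minimal polynomial. Thus $d$, $d_0$ and $d_1$ are the same for $\lambda^k$ as for $\lambda$.

\section{Unachieved numbers}\label{s:un}

The prime $2$ enters because a transition matrix, reduced modulo $2$, is the map induced on cellular $1$-chains with coefficients in $\FF_2$.

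\begin{prop}\label{p:crude}
The stretch factor of a fully irreducible $\phi\in\outr$ satisfies $d\leq3r-3$ and $d_0\leq2r-3$.
\end{prop}

\begin{proof}
Take a train track representative with all valences at least three, so that $|\mE|\leq3r-3$. The minimal polynomial of the stretch factor divides the characteristic polynomial of the transition matrix. Modulo $2$, this matrix is invertible on the $r$-dimensional space of cycles. So $0$ is an eigenvalue of multiplicity at most $|\mE|-r$.
\end{proof}

The next obstruction depends on the ideal Whitehead graph and not only on the index list.

\begin{prop}\label{p:nec}
Let $\phi\in\outr$ be ageometric of deficit $\delta$, and suppose that exactly $\ell'$ components of $\iw(\phi)$ are not bipartite. If $\ell'\geq1$, then the stretch factor of $\phi$ satisfies $d_1\leq r+\ell'-1$ and $d_0\leq\delta-1$. If $\ell'=0$, then $d_1\leq r$ and $d_0=0$.
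\end{prop}

\begin{proof}
Let $f\colon\Gam\to\Gam$ represent a power of $\phi$ and have no pNPs. After taking a further power, $f$ sends every vertex to a fixed vertex and every direction to a fixed direction. Let $\lambda$ be the spectral radius of $A_f$.

Every vertex has at least two gates. Some gate contains two directions, since otherwise $f$ would be a homeomorphism. The sum over all vertices of the number of gates minus $2$ is therefore at most $2r-3$. The fixed vertices contribute $\sum(k_i-2)$. Hence at most $\delta-1$ nonfixed vertices have three or more gates.

We now give signs $\pm1$ to the directions at certain vertices. At a fixed vertex with bipartite stable Whitehead graph, sign the fixed directions according to a bipartition. If $f(v)$ is such a vertex, give each direction at $v$ the sign of its image. At each remaining vertex with two gates, which is necessarily nonfixed, give the two gates opposite signs. At every signed vertex, each taken turn joins directions of opposite signs. The set $U$ of unsigned vertices consists of $\ell'$ fixed vertices and at most $\delta-1$ others, which $f$ maps to those $\ell'$.

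For a signed vertex $v$, let $\partial_v\colon\ZZ^{\mE}\to\ZZ$ send an edge to the sum of the signs of its directions at $v$. The turns inside $f(e)$ contribute nothing to $\partial_v[f(e)]$, so
$$\partial_v\circ A_f=\sum_{f(v')=v}\partial_{v'}.$$
All the vertices $v'$ in this sum are signed. Thus $Y=\bigcap\ker\partial_v$ is an $A_f$-invariant direct summand of $\ZZ^{\mE}$. Since $|\partial_v[f^n(e)]|\leq2$, the Perron--Frobenius eigenvector $\lim\lambda^{-n}A_f^ne$ lies in $Y\otimes\RR$. So the minimal polynomial of $\lambda$ divides the characteristic polynomial of $A_f$ on $Y$.

Modulo $2$, the map $\partial_v$ is the coefficient of $v$ in the boundary of a chain. Hence $Y/2Y$ is an invariant subspace of $H_1(\Gam,U;\FF_2)$. Let $Q$ be the characteristic polynomial of $f$ on $H_1(\Gam;\FF_2)$. It has degree $r$, and $Q(0)\neq0$. By the exact sequence of the pair, the characteristic polynomial on $H_1(\Gam,U;\FF_2)$ is $Q$ if $\ell'=0$, and is
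$$Q(X)\,(X-1)^{\ell'-1}X^{|U|-\ell'}$$
otherwise. The minimal polynomial of $\lambda$ divides it modulo $2$, which gives the bounds.
\end{proof}

\section{Constructing representatives}\label{s:con}

In this section we fix a stratum $\mS(r;k_1,\dots,k_\ell)$ and a Perron number $\lambda$ with $d_1\leq r+\ell-1$ and $d_0\leq\delta-240$. We write $\mu=\lambda^k$, where $k$ tends to infinity along a sequence. The symbols $O$ and $o$ refer to this limit, with constants depending on $\lambda$ and the stratum.

\subsection{Underlying strategy}

We find an endomorphism $M$ of a lattice $\Lambda$ with eigenvalue $\mu$, a weighting $L\colon\ZZ^{\mE}\to\Lambda$, and a composition of legal maps transforming $L$ into $ML$.

The difficulty is that the other conjugates of $\mu$ may be nearly as large as $\mu$ on a logarithmic scale. We need many loops whose lengths are close to $\mu$, and we cannot afford to multiply two such lengths. So once the image of an edge has become long, later moves may cross that edge only a bounded number of times. We deal with this by making $M$ nearly triangular and treating the edges from the top down. The vector to be added to an edge is prepared a few rounds in advance, while the edges needed for it are still short. It is kept in one of a bounded number of ``registers,'' which are then reused. A register can only supply a multiple of $4$, so all residues modulo $4$ have to be arranged beforehand.

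\subsection{Nearly triangular matrices}

\begin{lem}\label{l:matrix}
Suppose that $\epsilon_1,\dots,\epsilon_N\in\{0,1\}$ includes at least $d_0$ zeros and at least $d_1$ ones. Let $\Lambda$ be the free abelian group with basis $x_1,\dots,x_N$. For a sequence of $k$ tending to infinity, there is an endomorphism $M$ of $\Lambda$ with eigenvalue $\mu$ such that:
\begin{enumerate}
\item $Mx_j\equiv\epsilon_jx_j\pmod4$ for all $j$;
\item for $j<N$, the vector $Mx_j$ is a combination of $x_1,\dots,x_{j+1}$, and $Mx_j=o(\mu)$;
\item $Mx_N=\mu(\xi+o(1))$ for a fixed $\xi\in\Lambda\otimes\RR$ whose last coordinate is $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiply the minimal polynomial of $\mu$ by powers of $X$ and $X-1$ to get a polynomial $P$ of degree $N$ that is congruent to $\prod(X-\epsilon_i)$ modulo $2$. Let $k$ run through the factorials. Then each $\lambda_i^k$ tends $2$-adically to $0$ or to $1$, so $P\equiv\prod(X-\epsilon_i)\pmod{4^N}$ for large $k$.

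Fix an odd prime $q$ that splits completely in the normal closure of $\QQ(\lambda)$. Then $P$ is a product of linear factors over $\ZZ_q$. Let $D$ be the least integer of the form $4q^i$, with $i\geq0$, that bounds the moduli of all complex roots of $P$ other than $\mu$. As $\lambda$ is Perron, $D=o(\mu)$. By the Chinese remainder theorem there are integers $n_i\equiv\epsilon_i\pmod4$ with
$$P\equiv\prod_{i=1}^N(X-n_i)\pmod{D^N}.$$
Put $y_j=D^{1-j}\prod_{i<j}(X-n_i)$ for $1\leq j\leq N$. Let $\Lambda$ be the lattice these span in $\QQ[X]/(P)$; it contains all integer polynomials. We have $Xy_j=n_jy_j+Dy_{j+1}$ for $j<N$, and
$$Xy_N-n_Ny_N=D^{1-N}\Big(\prod_{i=1}^N(X-n_i)-P\Big)\in D\Lambda .$$
So multiplication by $X$ is an endomorphism $M$ of $\Lambda$. It has characteristic polynomial $P$ and satisfies (1) in the basis $(y_j)$.

We change this basis by a unitriangular matrix congruent to the identity modulo $4$, which preserves (1). Let $x_1=y_1$. Given $x_1,\dots,x_j$ with $j<N$, write
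$$Xx_j=Dy_{j+1}+\sum_{i\leq j}(4Dc'_{ij}+c_{ij})x_i,\qquad 0\leq c_{ij}<4D,$$
with integer coefficients, and put $x_{j+1}=y_{j+1}+4\sum_i c'_{ij}x_i$. Then $Xx_j=Dx_{j+1}+\sum_i c_{ij}x_i$, which proves (2).

By this recurrence, $x_j$ is a monic polynomial of degree $j-1$ in $Z=X/D$ with bounded coefficients. Hence $1,Z,\dots,Z^{N-1}$ are bounded combinations of the $x_j$. As a polynomial in $Z$, the polynomial $D^{-N}P$ is monic, with one root $\mu/D$ and all other roots of modulus at most $1$. Its coefficients are therefore $O(\mu/D)$. The vector $Mx_N$ is represented by the polynomial $D(Zx_N-D^{-N}P)$, of degree less than $N$, so $Mx_N=O(\mu)$. The trace of $M$ shows that its last coordinate is $\mu+O(D)$. Passing to a subsequence gives (3).
\end{proof}

\subsection{The graph}\label{ss:graph}

The graph $\Gam$ has a vertex $o$, which will be the singularity with $k_1$ gates. Three gates $G_1,G_2,G_3$ at $o$, indexed modulo $3$, contain many directions. Every other gate of $\Gam$, at any vertex, consists of a single direction. A path \emph{runs from $G_i$ to $G_j$} if its initial direction is in $G_i$ and its terminal direction is in $G_j$. A \emph{standard loop} is a legal loop running from $G_1$ to $G_2$. A concatenation of standard loops is standard.

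We first attach the following at $o$.
\begin{itemize}
\item Loops $a_i$ from $G_i$ to $G_{i+1}$ and $b_i$ from $G_i$ to $G_i$, for $i=1,2,3$. They form a rose $\Gam_0$. We write $a=a_1$.
\item Two loops $p$ and $t$ from $G_1$ to $G_2$.
\item Sixty-eight \emph{registers}. A register consists of an edge $s$ from $o$ to a new vertex, with initial direction in $G_3$, and a loop $z$ at that vertex. Sixteen registers are \emph{reusable}; they form four \emph{batches} of four, indexed modulo $4$. The other fifty-two are \emph{single-use}.
\end{itemize}

Next take vertices $v_2,\dots,v_\ell$ and $n_0$ \emph{auxiliary} vertices, where $n_0=\delta-153$ if $k_1$ is odd and $n_0=\delta-152$ if $k_1$ is even. Since $\delta\equiv\sum k_i\pmod2$, the auxiliary vertices together with the $v_i$ having $k_i$ odd can be grouped into pairs. Call these pairs, and the remaining single vertices $v_i$, \emph{stations}. Number the stations from $1$, arranging that the first forty are pairs of auxiliary vertices, and let $o$ be station $0$. Each station has a \emph{left} and a \emph{right} vertex, which coincide if the station is a single vertex. The remaining edges come in \emph{cells} $\Delta_1,\dots,\Delta_n$, in the following order.
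\begin{itemize}
\item For each station $j\geq1$, the cell $\Delta_j$ has a left and a right \emph{rail edge}, oriented from the corresponding vertex of station $j-1$ to that of station $j$. If station $j$ is a pair, $\Delta_j$ also has a \emph{rung} joining its two vertices. The left rail edge of $\Delta_1$ starts in $G_3$. The right one starts in $G_3$ if $k_1$ is odd, and in a gate of its own if $k_1$ is even.
\item The next cell is a single edge, the \emph{cap}, joining the left and right vertices of the last station.
\item Then come loops, one per cell, bringing the valence of each $v_i$ up to $k_i$ and the number of gates at $o$ up to $k_1$.
\item The last cell $\Delta_n$ is a loop $w$ from $G_3$ to $G_3$.
\end{itemize}
Put $\Gam_j=\Gam_0\cup\Delta_1\cup\dots\cup\Delta_j$, with $\Delta_j$ empty for $j>n$. No direction of a cell lies in $G_1$ or $G_2$.

The valence of $o$ is $k_1+85$ if $k_1$ is odd and $k_1+84$ if $k_1$ is even. The $68$ register vertices and the $n_0$ auxiliary vertices are trivalent. So the sum over all vertices of the valence minus $2$ is $\sum(k_i-2)+\delta=2r-2$, and $\Gam$ has rank $r$.

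\begin{nt}[The loops $\gamma_e$]
For each edge $e$ of $\Gam_n$, suitably oriented, we fix a standard loop $\gamma_e=\alpha e\beta$ crossing $e$ exactly once. For the edges of $\Gam_0$ we take
\begin{equation}\label{e:rose}
a,\quad a\bar a_2,\quad \bar a_3a,\quad b_1\bar a_2,\quad \bar a_3b_2,\quad ab_3a ,
\end{equation}
whose counts form a basis of the lattice spanned by the edges of $\Gam_0$. For a rail edge, a rung or the cap, the loop starts with $a$, runs up one rail, crosses the cell of $e$, returns along the other rail, and ends with $a$. When $e$ is a rail edge, it runs up the rail containing $e$. For the other cells, the loop starts with $a$, follows a rail to the vertex of $e$, crosses $e$, returns, and ends with $a$. Thus $\gamma_e\subset\Gam_j$ whenever $e\subset\Gam_j$.
\end{nt}

We will use the standard fact that, in a finite connected graph with all valences at least two, every reduced edge path extends to a cyclically reduced closed path. If the graph is not a circle, the path can also be extended to reach any given vertex.

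\begin{lem}\label{l:loops}
\begin{enumerate}
\item Let $e$ be an edge of $\Delta_1\cup\dots\cup\Delta_j$ whose endpoints have valence at least three in $\Gam_j$. Then $2e$ lies in the group generated by the counts of the standard loops in $\Gam_j$.
\item There is a standard loop $\omega_0$ that avoids $t$ and takes every legal turn involving neither $t$ nor $\bar t$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Call a closed path \emph{cyclically legal} if its square is legal. The count of a cyclically legal path in $\Gam_j$ lies in the group in question. Indeed, if it crosses $e'$, then it or its reverse can be spliced into $\gamma_{e'}$ at $e'$.

At each end of $e$, choose a cyclically legal path based there whose initial and terminal directions are outside the gate of that end. At $o$ we can use $a$. Elsewhere, take a cyclically reduced path in $\Delta_1\cup\dots\cup\Delta_j$ through a turn not involving that end of $e$, and insert $a$ at each passage through $o$. If $\rho$ and $\rho'$ are these two paths, then $\rho e\rho'\bar e$ is cyclically legal and $2e=[\rho e\rho'\bar e]-[\rho]-[\rho']$.

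(2) Extend a given turn in both directions by reduced paths until they first reach $o$. The result is legal. It becomes standard after prefixing $a$ or $\bar a_3$ and appending $a$ or $\bar a_2$, where necessary. Concatenate the loops so obtained.
\end{proof}

\begin{nt}[Proxies]
To each auxiliary vertex $v$ we assign a path $\zeta_v$, which is trivial or a standard loop. The eighty vertices of the first forty stations are called \emph{proxies}; all other auxiliary vertices get the trivial path. Both vertices of station $1$ and the right vertex of station $2$ get the trivial path, and the left vertex of station $2$ gets $t$. The twenty-four vertices of stations $3,\dots,14$ get the six loops \eqref{e:rose}, the loops $p$ and $awa$, and the loops $asz\bar sa$ of the sixteen reusable registers. The fifty-two vertices of stations $15,\dots,40$ get the loops $asz\bar sa$ of the single-use registers.
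\end{nt}

For an auxiliary vertex $v$, let $e_v$ be the rail edge ending at $v$, write $\gamma_{e_v}=\alpha e_v\beta$, and put
$$\pi_v=[\alpha e_v]-p-[\zeta_v]\in\ZZ^{\mE}.$$
Let $\chi_v\colon\ZZ^{\mE}\to\ZZ$ be $-1$ on $e_v$, be $1$ on the other two edges at $v$, and be $0$ elsewhere. As $\alpha e_v$ follows a rail, $\chi_v(\pi_v)=-1$ and $\chi_{v'}(\pi_v)=0$ for $v'\neq v$. For each edge $e$ outside the registers, put
$$\hat e=e+\sum_v\chi_v(e)\pi_v .$$
Let $\mB$ consist of the edges of $\Gam_0$, the edges $p$ and $t$, the vectors $s$ and $2s+z$ for each register, the vectors $\pi_v$, and the vectors $\hat e$ for those edges $e$ of the cells that are not of the form $e_v$. List the cells last, in order, with rail edges before rungs. Then $\mB$ is unitriangular with respect to the edges, so it is a basis of $\ZZ^{\mE}$.

Let $\Pi$ be the projection of $\ZZ^{\mE}$ that kills each $s$ and each $\pi_v$ and fixes the rest of $\mB$. On the elements of $\mB$ other than the $s$, it agrees with $\mathrm{id}+\sum_v\chi_v(\cdot)\pi_v$. Hence $\Pi e=\hat e$ for every edge outside the registers.

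Finally, let $e^\flat$ and $e^\sharp$ be the left and right rail edges of $\Delta_2$. If $\rho_v$ is the rail segment from a vertex $v'$ of station $1$ to a proxy $v$, then
\begin{equation}\label{e:proxy}
[\rho_v]=\pi_v-\pi_{v'}+[\zeta_v].
\end{equation}
In particular, $\Pi e^\flat=t$.

\subsection{The moves}

In the following maps, edges that are not mentioned are fixed.
\begin{description}
\item[Twist] $p\mapsto p\omega$ or $t\mapsto t\omega$. Here $\omega$ is a standard loop avoiding the edge being changed.
\item[Rewriting a register] $s\mapsto\bar a_2^{\,4}\omega$ and $z\mapsto\omega'sz\bar s$. Here $\omega$ and $\omega'$ are standard loops avoiding that register.
\item[Insertion at an edge $e$ of $\Gam_n$] $p\mapsto\gamma_ep$ and $e\mapsto e\beta p\,\omega\,\alpha e$. Here $\gamma_e=\alpha e\beta$, and $\omega$ is trivial or is a standard loop avoiding $e$ and $p$.
\item[Slide at an auxiliary vertex $v$] Let $e=e_v$ and $\gamma_e=\alpha e\beta$. Let $e_1,e_2$ be the other edges at $v$, oriented away from $v$. Let $\zeta=\gamma_ep$ if $\zeta_v=p$, and $\zeta=\zeta_v$ otherwise. The move is
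$$p\mapsto\gamma_ep,\qquad e\mapsto e\beta p\zeta,\qquad e_1\mapsto\zeta^3\alpha ee_1,\qquad e_2\mapsto\bar a_2^{\,4}\zeta^3\alpha ee_2 .$$
\end{description}

\begin{lem}\label{l:moves}
Each move is a legal map. A rewriting sends the vertex of its register to $o$, and a slide at $v$ sends $v$ to $o$. Apart from this, the moves fix all vertices and send each gate into itself.
\end{lem}

\begin{proof}
Since $\bar a_2$ runs from $G_3$ to $G_2$, all the displayed paths are legal. In a rewriting, the directions $\bar s,z,\bar z$ go into $G_2,G_1,G_3$ respectively. In a slide, so do $\bar e,e_1,e_2$. Every other direction stays in its gate.

Free groups of finite rank are Hopfian. It thus suffices to check that each move is onto on the groupoid of path classes between the vertices it fixes. This is clear for a twist. A rewriting multiplies the generator $sz\bar s$ on both sides by words in the other generators. For an insertion, the image contains all edges other than $e$ and $p$, along with $\gamma_ep$ and $\gamma_ep\omega\gamma_e$. So it contains $\gamma_e$, $e$ and $p$.

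For a slide, the groupoid is generated by $ee_1$, $ee_2$, $p$ and the fixed edges. The image contains $\alpha$, $\gamma_ep$ and $\zeta$, and therefore $e\beta p\zeta=\bar\alpha(\gamma_ep)\zeta$. From the images of $ee_1$ and $ee_2$ we then recover $ee_1$ and $ee_2$. Hence the image contains $\gamma_e$, and so $p$.
\end{proof}

\begin{df}[Operations]
The \emph{readout} of a register is the standard loop
$$\theta=c\,sz^2\bar s\,c\,sz\bar s\,c\,sz\bar s\,c,\qquad[\theta]=4c+4(2s+z)-2s,$$
where $c=a$ for a reusable register and $c=t$ for a single-use one.
\begin{itemize}
\item To \emph{load} a register \emph{over $\Gam_j$} is to rewrite it with $\omega=t^4\tau$ and $\omega'=t^4\tau'$, where $\tau$ and $\tau'$ are standard loops in $\Gam_j$.
\item To \emph{finish} an edge $e$ of $\Gam_n$ with a register is to apply three insertions at $e$, the first two with $\omega$ trivial and the third with $\omega=\theta$. To \emph{finish} $p$ is to apply the twist $p\mapsto p\theta$.
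\item To \emph{collapse} an auxiliary vertex $v$ is to apply two insertions at $e_v$ with $\omega$ trivial, and then the slide at $v$.
\end{itemize}
Here and below, moves are listed in the order in which they transform weightings.
\end{df}

\begin{lem}\label{l:mod4}
Let $y$ be a weighting.
\begin{enumerate}
\item Finishing an edge $e$ of $\Gam_n$ adds $8y(p)+12y(\gamma_e)+y(\theta)$ to $y(e)$, adds $4y(p)+8y(\gamma_e)$ to $y(p)$, and changes nothing else.
\item Collapsing $v$ changes only the weights of $p$ and of the three edges at $v$. The changes are fixed integer combinations of the weights of $p$, $a_2$, $\zeta_v$ and the edges of $\gamma_{e_v}$. Modulo $4$, the new weighting is $y+y(\pi_v)\chi_v$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=y(p)$ and $T=y(\gamma_e)$. Successive insertions with trivial $\omega$ change this pair to $(P+T,P+2T)$, then to $(2P+3T,3P+5T)$, and then to $(5P+8T,8P+13T)$. The weights of $\alpha$ and $\beta$ do not change. This gives (1).

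In (2), the edge $e=e_v$ has weight $y(e)+3P+4T$ after the two insertions. The slide gives $p$ the weight $5P+8T\equiv P$, and the path $\zeta$ has weight congruent to $y(\zeta_v)$ in all cases. The new weight of $e$ is congruent to $P-y(\alpha)+y(\zeta_v)=y(e)-y(\pi_v)$. The weights of $e_1$ and $e_2$ increase by amounts congruent to $3y(\zeta_v)+y(\alpha)+y(e)+3P\equiv y(\pi_v)$.
\end{proof}

Since $\chi_{v'}(\pi_v)=0$ for $v'\neq v$, collapsing $v'$ does not change the residue of $y(\pi_v)$. This has the following consequence, which we use twice.
\begin{itemize}
\item[$(*)$] Transform a weighting $y_0$ by collapses of distinct vertices, interspersed with operations that preserve the weights modulo $4$ of each $2s+z$ and of each edge outside the registers. Let $e$ be an edge outside the registers. Once its auxiliary endpoints have been collapsed, the weight of $e$ is congruent to $y_0(\Pi e)$ modulo $4$.
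\end{itemize}

One further map will exclude Nielsen paths.

\begin{lem}\label{l:legalize}
There is a legal map $g$, fixing every vertex and sending every gate into itself, with the following properties.
\begin{enumerate}
\item $A_g\equiv I\pmod4$.
\item $g$ preserves $\Gam_0$. It changes any other edge only by attaching paths in $\Gam_0$ at those of its ends that lie in $G_1\cup G_2\cup G_3$.
\item If $e$ and $e'$ are distinct directions in one gate, then $g(e)$ and $g(e')$ have a nontrivial common initial segment and then diverge at a legal turn, before either path ends.
\end{enumerate}
\end{lem}

\begin{proof}
For $m\neq0$, the path $B_i(m)=a_i(b_ia_{i+1})^m\bar a_i$ is legal and runs from $G_i$ to $G_i$. It is homotopic to $B_i(1)^m$. Let $g(b_i)=B_i(1)$. Assign distinct integers $m\geq2$ to the directions in $G_i$ other than $b_i$ and $\bar b_i$. Define $g$ on the remaining edges by attaching $B_i(m)B_{i+1}(1)$ in front of each such direction.

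The image of $g$ in $\pi_1$ contains the three elements $B_i(1)$, and hence all the attached paths. It therefore contains all loops avoiding the $b_i$, and so also the $b_i$. Thus $g$ is a legal map satisfying (2).

The images of the directions in $G_i$ begin with paths $B_i(m)$ for distinct $m\in\{-1,1,2,\dots\}$. Any two of these paths begin with $a_i$ and diverge at a turn formed by two of the directions $b_i$, $\bar a_i$, $\bar a_{i+1}$. These lie in three different gates, so (3) holds.

Properties (2) and (3) pass to powers of $g$. Since $g$ is a homotopy equivalence fixing the vertices, $A_g$ is invertible modulo $2$, and hence modulo $4$. So some power also satisfies (1).
\end{proof}

\subsection{The sequence of moves}\label{ss:seq}

Let $h=h_1\circ h_2\circ\cdots$, where $h_1,h_2,\dots$ are the following moves.
\begin{description}
\item[Step 1] Apply the twist $t\mapsto t\omega_0^4\tau$, with $\tau$ a standard loop in $\Gam_n$. Load every single-use register over $\Gam_n$.
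\item[Step 2] For $j=n+3,n+2,\dots,15$, carry out \emph{round $j$}:
\begin{itemize}
\item[(a)] If $j\geq18$, load the registers of batch $j-3$ over $\Gam_j$. Then apply a twist $t\mapsto t\tau$, with $\tau$ a standard loop in $\Gam_j$.
\item[(b)] If $j\leq n$, collapse the auxiliary vertices of station $j$, if there are any. Then finish the edges of $\Delta_{j+1}$, and then $p$, using different registers of batch $j$.
\end{itemize}
\item[Step 3] Collapse the vertices of stations $14,\dots,1$. Finish the fifty-one edges of $\Gam_{15}$, with $e^\sharp$ last, and then $p$, using different single-use registers. For $e^\sharp$, use $\theta t^{4\nu}$ in place of $\theta$, where $\nu\geq0$ is chosen below.
\item[Step 4] Rewrite every register with $\omega=\omega'=t^4$.
\end{description}
We call the loops $\tau$ and $\tau'$ occurring in the loadings and in the twists of $t$ the \emph{free loops}. They are chosen in Proposition \ref{p:main}.

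No move before part (b) of round $j$ changes an edge of $\Gam_j$. So every free loop runs over edges that have not yet been changed. Batch $j$ is loaded in round $j+3$, is read in round $j$, and is not loaded in between. An edge of $\Gam_n$ is finished only after its auxiliary endpoints have been collapsed, and it is never changed afterwards.

Let $t^*\colon\ZZ^{\mE}\to\ZZ$ be the $t$-coordinate. The \emph{multiplicity} $m$ is the weighting that equals $t^*$ just after the first move $h_1$ and is transformed by all the later moves. Let $C$ be its final value.

\begin{lem}\label{l:C}
The weighting $C$ does not depend on the free loops. It is positive on every edge, $C(t)=1$, and $C\equiv t^*\Pi\pmod4$. One can choose $\nu$ so that $C(e^\flat)$ and $C(e^\sharp)$ are coprime.
\end{lem}

\begin{proof}
A free loop has multiplicity zero when it is used. This gives the independence, and shows that $m(t)=1$ throughout. After any rewriting, $m(s)$ and $m(z)$ are positive multiples of $4$. So every readout that is used has multiplicity a positive multiple of $4$. Positivity follows, and the congruence follows from Lemma \ref{l:mod4} and $(*)$. In particular, $C(e^\flat)\equiv t^*(t)=1$ is odd. Increasing $\nu$ by one adds $4$ to $C(e^\sharp)$ and changes no other value of $C$.
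\end{proof}

We fix such a $\nu$.

\subsection{The weighting}

Call an element of $\mB$ \emph{active} unless it is $t$, an edge $s$, or a vector $\pi_v$ with $v$ a proxy. Each active element gets a \emph{level}. The edges of $\Gam_0$, the edge $p$ and the edge $w=\hat w$ have level $14$. The remaining $\hat e$ with $e\subset\Delta_j$, the $\pi_v$ with $v$ in station $j$, and the $2s+z$ of a register with its proxy in station $j$, have level $\max\{j,14\}$. Every level from $14$ to $n-1$ occurs, and no other does.

List the active elements in order of level, and let $N-1$ be their number. Set $\epsilon_i=0$ if the $i$th is some $\pi_v$ and $\epsilon_i=1$ otherwise, and set $\epsilon_N=1$. The number of zeros is $n_0-80\geq\delta-233\geq d_0$. Since $\Gam$ has $\ell+68+n_0$ vertices, the number of ones is
$$|\mE|-68-n_0=r+\ell-1\geq d_1 .$$
So Lemma \ref{l:matrix} provides $\Lambda$, $M$ and $\xi$. Write $u=x_N$, and let $\Lambda'$ be the span of $x_1,\dots,x_{N-1}$. For $j\geq14$, let $\Lambda_j$ be the span of $u$ and the $x_i$ of level at most $j$. Then $\Lambda_j=\Lambda$ for $j\geq n-1$, and $M(\Lambda_j\cap\Lambda')\subset\Lambda_{j+1}$.

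Define a weighting $x^0\colon\ZZ^{\mE}\to\Lambda'$ by sending the $i$th active element to $x_i$, each $s$ to $4x^0(a_2)$, and the rest of $\mB$ to $0$. Let $x$ agree with $x^0$ on all edges except $w$, and let $x(w)=x^0(w)+4\kappa$, where $\kappa\in\Lambda'$ is chosen below. Put
$$L=x+Cu,\qquad L'=LA_g .$$
Let $S_j\subset\Lambda$ be the semigroup of values of $L'$ on the standard loops in $\Gam_j$, and let $W_j$ be the group it generates. None of these objects depends on $k$. By construction and Lemma \ref{l:matrix},
\begin{equation}\label{e:cong}
Mx\equiv x\Pi\pmod4,\qquad L'\equiv L\pmod 4,\qquad L(t)=u,\qquad Mx(e)=o(\mu)\ \text{ for each edge }e .
\end{equation}

\begin{lem}\label{l:weights}
Let $j\geq14$.
\begin{enumerate}
\item Let $e$ be $p$, an edge of $\Gam_j$, or an edge of a register whose proxy is in one of the first $j$ stations. Then $L'(e)\in\Lambda_j$ and $Mx(e)\in\Lambda_{j+1}$.
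\item $2\Lambda_j\subset W_{j+1}$.
\item For a suitable $\kappa$, the vector $\xi$ is in the interior of the real cone spanned by $S_n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $j<n$, so that $e\neq w$. In the expansion of $e$ in $\mB$, only active elements of level at most $j$ and inactive elements occur. So $x(e)\in\Lambda_j\cap\Lambda'$. Now use Lemma \ref{l:legalize}(2).

(2) Again assume that $j<n$. Let $H$ be the lattice spanned by the edges of $\Delta_1\cup\dots\cup\Delta_j$ other than the two rail edges of $\Delta_1$. On $H$ we have $x=x^0$ and $L'=L$.

By \eqref{e:proxy}, $x(H)$ contains $x^0(\zeta_v)$ for every proxy $v$ in the first $j$ stations. It therefore contains the values of $x^0$ on the edges of $\Gam_0$, on $p$ and $w$, and on the vectors $2s+z$ of level at most $j$. It also contains the value $x^0(p)-x^0(a)$ of $x^0$ on the two rail edges of $\Delta_1$. The other active elements of level at most $j$ are combinations of the vectors just listed, of $t$, and of elements of $H$. Thus $x(H)=\Lambda_j\cap\Lambda'$.

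Also by \eqref{e:proxy}, $x(e^\flat)=x(e^\sharp)=0$. So $u\in L(H)$ by Lemma \ref{l:C}, and $L'(H)=\Lambda_j$. Every vertex of $\Gam_j$ has valence at least three in $\Gam_{j+1}$, so (2) follows from Lemma \ref{l:loops}(1).

(3) The graph $\Gam_{n-1}$ contains the cap, so all of its valences are at least three. The proof of (2) then gives $2\Lambda\subset W_{n-1}$. Thus the cone $\Sigma$ spanned by $S_{n-1}$ has nonempty interior. It does not depend on $\kappa$, and its nonzero vectors have positive $u$-coordinate because $C$ is positive.

Let $T>0$. As $\kappa$ varies, the vector $T\xi-L'(awa)$ runs through a translate of $4\Lambda'$. This translate lies in the hyperplane where the $u$-coordinate is $T$ minus a constant. For large $T$, the intersection of this hyperplane with the interior of $\Sigma$ contains a ball of large radius, and so it contains one of these vectors. For the corresponding $\kappa$, the vector $T\xi$ is in the interior of the cone spanned by $\Sigma$ and $L'(awa)\in S_n$.
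\end{proof}

We fix such a $\kappa$.

\subsection{Tracking the weights}

\begin{prop}\label{p:main}
For all large $k$ in the sequence, the free loops can be chosen so that $LA_gA_h=ML$.
\end{prop}

\begin{proof}
Transform $L'$ by the moves of Subsection \ref{ss:seq}. From the first move on, write the resulting weighting as
$$m\cdot Mu+y,$$
where $m$ is the multiplicity. We call $y$ the \emph{offset}. It too is transformed by all the moves after the first. Since $ML=C\cdot Mu+Mx$, we must arrange that the final offset is $Mx$.

We will choose vectors $\sigma_{n+3},\dots,\sigma_{18}\in4\Lambda$, put $\sigma_{17}=0$, and choose the free loops so that the following hold.
\begin{itemize}
\item[(i)] After the first move, $y(t)=-\sigma_{n+3}$. After the twist of $t$ in round $j$, $y(t)=-\sigma_{j-1}$.
\item[(ii)] After each loading of a register, $y(2s+z)=Mx(z)$.
\item[(iii)] Each time an edge $e$ is finished, its offset becomes $Mx(e)$.
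\end{itemize}
These conditions suffice. By (iii), the final offsets of $p$ and of the edges of $\Gam_n$ are correct. By (i), that of $t$ is $0=Mx(t)$. Step 4 then gives $s$ the offset $4Mx(a_2)=Mx(s)$, and by (ii) it gives $z$ the offset $Mx(z)$.

\smallskip
\noindent\emph{The demands.} By Lemma \ref{l:mod4}(1), condition (iii) prescribes the offset of each readout at the moment it is used. Call this vector its \emph{demand}. The demands can be computed one after another before any choice is made, by assuming that (i)--(iii) have held so far. Indeed, apart from the readouts, the collapses and finishings involve only the offsets of $p$, of the edges of $\Gam_n$, of the vectors $2s+z$, and of $t$. Every register has been loaded before its proxy is collapsed, and $t$ is involved only in Step 3, when its offset is $0$. Thus each demand is a fixed integer combination of vectors $L'(e)$ and $Mx(e)$. In particular, it is $o(\mu)$.

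Every demand lies in $4\Lambda$. To see this, let $y_0$ be the offset just after the first move. By (i) and \eqref{e:cong}, $y_0\equiv L-t^*u\pmod4$. Lemma \ref{l:C} gives $C\Pi\equiv t^*\Pi$, so
\begin{equation}\label{e:y0}
y_0\Pi\equiv x\Pi\equiv Mx\pmod4 .
\end{equation}
In particular $y_0(2s+z)\equiv Mx(z)$, since $x(s)\in4\Lambda$. So the loadings preserve the residues of the $y(2s+z)$, and the twists of $t$ preserve that of $y(t)$. If all earlier demands lie in $4\Lambda$, then the earlier finishings preserve all residues. By $(*)$ and \eqref{e:y0}, the edge $e$ about to be finished then has offset congruent to $Mx(e)$. Hence its demand lies in $4\Lambda$ as well.

The demands of round $j$ lie in $\Lambda_{j+2}$. At the start of round $j+1$, the edges of $\Gam_{j+1}$ still have offsets $L'(e)$. At the start of every round, $p$ has offset $L'(p)$ or $Mx(p)$. The collapses in rounds $j+1$ and $j$ involve only $p$, the edges of $\Gam_{j+1}$, and the vectors $2s+z$ of registers with proxies in stations $j+1$ and $j$. The finishings in round $j+1$ do not change the edges of $\Gam_{j+1}$. By Lemmas \ref{l:mod4} and \ref{l:weights}(1), the offsets of $p$ and of the edges of $\Gam_{j+1}$ therefore lie in $\Lambda_{j+2}$ throughout round $j$. So do the required values $Mx(e)$, and hence so do the demands. As $\Lambda_{j+2}$ is a direct summand of $\Lambda$, they lie in $4\Lambda_{j+2}$.

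\smallskip
\noindent\emph{The loadings.} Consider a loading in round $j$, counting those of Step 1 with round $n+3$. Let $\psi\in4\Lambda_{j-1}$ be the demand on that register, or let $\psi=0$ if the register is not read before its next rewriting. Let $\psi_c$ be the offset of the edge $c$ of its readout at the time of reading. This is $L'(a)$ for a reusable register and $0$ for a single-use one. By the formula for $[\theta]$, the demand is met and (ii) holds if the loading gives $s$ and $z$ the offsets
$$\psi_s=2\psi_c+2Mx(z)-\tfrac12\psi,\qquad\psi_z=Mx(z)-2\psi_s .$$
Let $\psi_0$ be the offset of $2s+z$ before the loading. It is $L'(2s+z)$ or $Mx(z)$, and in both cases it is congruent to $Mx(z)$ modulo $4$. The loading gives $s$ the offset $4L'(a_2)-4\sigma_j+L'(\tau)$, and it gives $z$ the offset $-4\sigma_j+L'(\tau')+\psi_0$. So suitable free loops exist provided that
\begin{equation}\label{e:load}
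4\sigma_j+\big(\psi_s-4L'(a_2)\big)\in S_j\qquad\text{and}\qquad4\sigma_j+\big(\psi_z-\psi_0\big)\in S_j .
\end{equation}
The two vectors in parentheses are $o(\mu)$ and do not depend on the $\sigma_i$. By Lemma \ref{l:weights} they lie in $2\Lambda_{j-1}\subset W_j$.

Choose finitely many elements of $S_j$ that generate $W_j$, and let $\varsigma_j$ be their sum. A vector in $W_j$ of size $o(\mu)$ is an integer combination of these elements with coefficients $o(\mu)$. It is therefore moved into $S_j$ by adding $T\varsigma_j$, for every integer $T$ beyond a threshold that is $o(\mu)$. For $j=18,\dots,n+3$ in turn, we can thus choose $\sigma_j=4T_j\varsigma_j=o(\mu)$ so that \eqref{e:load} holds for all loadings in round $j$ and also $\sigma_j-\sigma_{j-1}\in S_j$. The last condition provides the free loop for the twist of $t$ in round $j$.

\smallskip
\noindent\emph{The first move.} It remains to find a standard loop $\tau$ in $\Gam_n$ with
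$$L'(\tau)=Mu-\sigma_{n+3}-L'(t)-4L'(\omega_0).$$
Since $Mu\equiv u\equiv L'(t)\pmod4$, the right side lies in $4\Lambda\subset W_n$. It has the form $\mu(\xi+o(1))$. By Lemma \ref{l:weights}(3), there is a finite subset of $S_n$ that generates $W_n$ and spans a cone with $\xi$ in its interior. The right side is then a real combination of this subset in which all coefficients tend to infinity. Rounding the coefficients down leaves a bounded element of $W_n$, which is an integer combination with bounded coefficients. So the right side lies in $S_n$ for large $k$.
\end{proof}

\section{Achievable numbers}\label{s:ach}

We can now prove the theorems of the introduction.

\begin{thm}[Theorem B]\label{t:B}
Let $\mS=\mS(r;k_1,\dots,k_\ell)$ have deficit $\delta$, and let $\lambda$ be a Perron number. If $\mS$ achieves $\lambda$, then $d_1\leq r+\ell-1$ and $d_0\leq\delta-1$. If $d_1\leq r+\ell-1$ and $d_0\leq\delta-240$, then a power of $\lambda$ is the stretch factor of some $\phi\in\mS$ with $\iw(\phi)=K_{k_1}\sqcup\dots\sqcup K_{k_\ell}$.
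\end{thm}

\begin{proof}
The first statement follows from Proposition \ref{p:nec}. For the second, take $\Gam$, $g$ and $h$ from Section \ref{s:con}, with $k$ large and the free loops chosen by Proposition \ref{p:main}. Then $f=h\circ g$ is a legal map of a graph of rank $r$. It is therefore a train track representative of some $\phi\in\outr$.

\smallskip
\noindent\emph{The eigenvalue.} Let $\eta\colon\Lambda\to\RR$ satisfy $\eta M=\mu\eta$, normalized so that $\max_i|\eta(x_i)|=1$. For $i<N$ we have $\mu\eta(x_i)=\eta(Mx_i)=o(\mu)$, so $\eta(x_i)=o(1)$. For large $k$ we may thus assume that $\eta(u)=1$. Then $\eta L(e)=C(e)+o(1)>0$ for every edge $e$. By Proposition \ref{p:main}, $\eta L$ is a positive left eigenvector of $A_gA_h$ with eigenvalue $\mu$. Hence $\mu$ is the spectral radius of $A_gA_h$, and so also of $A_f=A_hA_g$.

\smallskip
\noindent\emph{Whitehead graphs.} Since $C$ is positive, every path $f(e)$ contains $h_1(t)=t\omega_0^4\tau$ or its reverse. So $A_f$ is positive, and $f$ takes every legal turn involving neither $t$ nor $\bar t$. It takes the turn between $\bar t$ and the first direction of $\omega_0$. It also takes a turn involving the direction $t$, because $f^2(e)$ crosses $t$ in its interior. Every vertex has at least three gates, so all local Whitehead graphs are connected.

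\smallskip
\noindent\emph{Nielsen paths.} By Lemma \ref{l:legalize}(3), $f$ identifies the directions in each gate. The gates of $f$ are thus the ones we chose. Let $\rho$ be a reduced path with exactly one illegal turn, and extend it, if necessary, to an edge path. By the same lemma, the $g$-images of its two legal halves lift to a tripod in the universal cover, all three of whose central turns are legal. So $g(\rho)$ tightens to a legal path, and hence so does $f^i(\rho)$ for every $i\geq1$. Thus $\rho$ is not a pNP, and $f$ has no pNPs.

\smallskip
By Propositions \ref{p:fic} and \ref{p:age}, $\phi$ is fully irreducible and ageometric. Its stretch factor is $\mu=\lambda^k$. By Lemma \ref{l:moves}, $f$ fixes $o,v_2,\dots,v_\ell$ and sends all other vertices to $o$. The fixed vertices have $k_1,\dots,k_\ell$ gates, each of which is sent into itself. Any two gates at a fixed vertex are joined by a taken turn, and the image of this turn joins their periodic directions. The stable Whitehead graphs are therefore the complete graphs $K_{k_i}$.
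\end{proof}

\begin{thm}[Theorem A]
Let $\lambda$ be a Perron number and let $r(\lambda)=\max\{(d+3)/3,(d_0+3)/2\}$. The fully irreducible elements of $\outr$ do not achieve $\lambda$ if $r<r(\lambda)$, and they do achieve $\lambda$ if $r\geq r(\lambda)+120$.
\end{thm}

\begin{proof}
The first statement is Proposition \ref{p:crude}. Suppose that $r\geq r(\lambda)+120$, and put $\ell=2r-242-d_0$. Then $\ell\geq1$. The stratum with $k_1=\dots=k_\ell=3$ has deficit $2r-2-\ell=d_0+240$, and
$$r+\ell-1=3r-243-d_0\geq d-d_0=d_1 .$$
By Theorem \ref{t:B}, this stratum achieves $\lambda$.
\end{proof}

\end{document}
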